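\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\renewcommand\P{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Hlim{H^3_{\mathrm{lim}}}
\newcommand\pgap{\vspace{5pt}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}

\begin{document}

\title[Killing the fundamental group of a Calabi--Yau threefold]{Killing the fundamental group of a Calabi--Yau threefold via degeneration}
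\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Calabi--Yau threefold whose fundamental group is normally generated by $r$ elements has a transition to a simply-connected Calabi--Yau threefold, provided that $h^{2,1}\geq 20+r$. The proof uses a Lefschetz formula in families. This works in any dimension, and also shows that moduli spaces of non-simply-connected Calabi--Yau manifolds are quasi-affine.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y$ be a Calabi--Yau threefold, meaning a smooth complex projective threefold with trivial canonical bundle and finite fundamental group. The standard way to produce a new such threefold from $Y$ is by a \emph{transition}:
\begin{equation}\label{transition}
Y \xrightarrow{\ \text{degenerate}\ } Y_0 \xleftarrow{\ \text{crepant}\ } \widehat{Y} \xrightarrow{\ \text{smooth}\ } Y'
\end{equation}
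We deform $Y$ to a threefold $Y_0$ with canonical singularities and trivial canonical bundle, take a projective crepant model $\widehat Y$ with $\Q$-factorial terminal singularities, and smooth any singularities that are left. Reid's fantasy \cite{Rei}, in the projective form discussed by Gross \cite{Gro}, is the hope that transitions join up the families of Calabi--Yau threefolds into a single web.
\pgap

The first thing standing in the way is the fundamental group. The most common transitions are those where $Y_0$ has only nodes, and these leave $\pi_1$ unchanged. So one part of the problem is to decide whether $Y$ can be joined to any simply-connected threefold at all. If we write $Y=X/G$, with $X$ the universal cover, then we would like to degenerate $X$ until the action of $G$ acquires fixed points, while keeping the singularities canonical.
\pgap

When $X$ is cut out by invariant equations in some ambient space there is an obvious thing to try: move the equations until $X$ hits a fixed point of the ambient space (see Example \ref{eg.quintic}). This leads to the hyperconifold transitions of Davies \cite{Dav1, Dav2}, who raised the possibility that they attach the non-simply-connected threefolds to the rest of the web. But an abstract $Y$ comes with no equations to move. It is not even clear that a complete non-trivial family has to contain a singular fibre, and for K3 surfaces this is false \cite{BKPS}.
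\pgap

In this paper we solve the problem for every $Y$ with enough moduli. If $\pi_1(Y)$ is normally generated by $r$ elements and
$$h^{2,1}(Y)\geq 20+r$$
then a single transition takes $Y$ to a simply-connected Calabi--Yau threefold. And any Calabi--Yau threefold whatsoever is joined by a chain of transitions to one which either is simply-connected or has $h^{2,1}\leq 20$. Both statements follow from Theorem \ref{thm.main}, which we prove in Section \ref{sec.degeneration}.

The fixed points are produced by a general mechanism, explained in Section \ref{sec.Lefschetz}, which has nothing to do with dimension three. It says that the Hodge line bundle is torsion wherever $G$ acts freely. One consequence is that moduli spaces of non-simply-connected Calabi--Yau manifolds are quasi-affine in all dimensions (Theorem \ref{thm.affine}).

\begin{rem}
Our result is not a complete answer, since it leaves open the case $h^{2,1}\leq 20$. The number 20 comes from the moduli of K3 surfaces and we don't claim it is optimal. But degenerating $Y$ cannot work in all cases, as we explain in Remark \ref{rem.necessary}.

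Note also that we say nothing about the singularities of $Y_0$ except that they are canonical. They need not be hyperconifolds, and $\widehat Y$ need not be smooth. This is why we include the last step in \eqref{transition}.
\end{rem}

\begin{rem}
For Enriques surfaces quasi-affineness is a theorem of Borcherds \cite{Bor}. It was reproved by Pappas \cite{Pap} using Grothendieck--Riemann--Roch, and our Lemma \ref{lem.support} is an equivariant version of his idea which allows singular fibres. We understand that Yoshikawa has announced an approach to the even-dimensional analogues of Enriques surfaces using analytic torsion.

For threefolds the criteria that we know of for excluding complete curves from the moduli space use the BCOV invariant \cite{FL, EFM}. They need a numerical hypothesis such as $\chi(Y)>-24$, and they give no information about $\pi_1$.
\end{rem}

\begin{rem}
The link between canonical singularities and the limiting Hodge structure goes back to Wang \cite{Wan}. The picture behind Lemma \ref{lem.19}, that all worse degenerations are collapsed by the Hodge line bundle, is that of the Baily--Borel compactification. For Calabi--Yau varieties this has been constructed in \cite{BFMT}, but we only need intersection numbers and so we won't use it.
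\end{rem}

\section{The Lefschetz approach}\label{sec.Lefschetz}

Suppose $X$ is a simply-connected projective manifold of dimension $n\geq 2$, with trivial canonical bundle and with $H^i(X,\cO)=0$ for $0<i<n$. If a finite group $G$ acts freely on $X$ then we'll call $Y=X/G$ a \emph{Calabi--Yau quotient}. How can we force an element $g\neq 1$ of $G$ to develop a fixed point?

On $X$ itself the holomorphic Lefschetz number of $g$ is zero, which tells us that:
\begin{equation}\label{sign}
g \mbox{ acts on } H^n(X,\cO) \mbox{ by } (-1)^{n+1}
\end{equation}
So for odd $n$ the canonical bundle of $Y$ is trivial, and for $n=3$ we are discussing exactly the Calabi--Yau threefolds. For even $n$ a non-trivial quotient is an analogue of an Enriques surface.

The Lefschetz number vanishes because $H^0$ cancels against $H^n$. But in a family these two spaces become two line bundles, and there is no reason for them to cancel any more.
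\pgap

To make this precise, let $B$ be a quasi-projective variety (our varieties are irreducible). By a \emph{$G$-family} we mean a flat projective morphism $f:\cX\to B$, with an action of $G$ on $\cX$ over $B$, such that:
\begin{enumerate}
\item $f_*\cO_\cX=\cO_B$, and $R^if_*\cO_\cX=0$ for $i\neq 0,n$.
\item $R^nf_*\cO_\cX$ is a line bundle, on which $G$ acts as in \eqref{sign}.
\end{enumerate}
Since these direct images are locally free they commute with base change, so a pull-back of a $G$-family is a $G$-family. The \emph{Hodge line bundle} is
$$\lambda = (R^nf_*\cO_\cX)^{-1}$$
and for each $g\in G$ we have a closed subset:
$$B_g=\{b\in B \;:\; g \mbox{ has a fixed point on the fibre } X_b\}$$

\begin{lem}\label{lem.support}
Let $Z\subset B$ be a closed subvariety of dimension $d\geq 1$ which is not contained in $B_g$. Then the class
$$c_1(\lambda)\cap[Z]\;\in \CH_{d-1}(Z)_\Q$$
is represented by a $\Q$-cycle supported on $Z\cap B_g$.
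\end{lem}
\begin{proof}
Let $U=Z\setminus B_g$, and let $\Gamma$ be the cyclic group generated by $g$. Write $G_0$ for the Grothendieck group of coherent sheaves. The fixed locus of $\Gamma$ in $\cX_U$ is empty, so by Thomason's localization theorem \cite[Th\'eor\`eme 2.1]{Tho} the $R(\Gamma)$-module $G_0^\Gamma(\cX_U)$ vanishes once we invert all the virtual characters which are non-zero at $g$. In particular $[\cO_{\cX_U}]$ is annihilated by some $a\in R(\Gamma)$ with $a(g)\neq 0$.

Push this relation forward to $G_0^\Gamma(U)=G_0(U)\otimes R(\Gamma)$, evaluate at $g$, and divide by $a(g)$. Using \eqref{sign} we get:
$$[\cO_U]-[\lambda^{-1}]=0\quad\in G_0(U)\otimes\C$$
Now apply the Riemann--Roch transformation $\tau$ of \cite[Theorem 18.3]{Ful}. This gives
$$\big(1-e^{-c_1(\lambda)}\big)\cap\tau(\cO_U)=0$$
and $\tau(\cO_U)$ is $[U]$ plus terms of lower dimension. Hence $c_1(\lambda)\cap[U]$ is zero in $\CH_{d-1}(U)_\Q$, and the result follows from the localization sequence for Chow groups.
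\end{proof}

If $B$ is projective we can apply this repeatedly. For a closed subvariety $Z$ let us write:
$$\deg Z=c_1(\lambda)^{\dim Z}\cdot Z$$

\begin{lem}\label{lem.cut}
Suppose that $B$ is projective of dimension $h$, and that $\deg B\neq 0$. Take any $g_1,\ldots,g_r\in G$ with $r\leq h$. Then there is a closed subvariety
$$Z\subset B_{g_1}\cap\ldots\cap B_{g_r}$$
with $\dim Z\geq h-r$ and $\deg Z\neq 0$.
\end{lem}
\begin{proof}
For $r=0$ take $Z=B$. Now suppose $Z'$ works for $g_1,\ldots,g_{r-1}$, so that $\dim Z'\geq h-r+1\geq 1$. If $Z'\subset B_{g_r}$ we can take $Z=Z'$. If not, Lemma \ref{lem.support} says that
$$c_1(\lambda)\cap[Z']=\sum a_i[Z_i]$$
for some rational numbers $a_i$ and some prime divisors $Z_i\subset Z'$ lying in $B_{g_r}$. Then $\sum a_i\deg Z_i=\deg Z'\neq 0$, so one of the $Z_i$ will do.
\end{proof}

\begin{eg}\label{eg.quintic}
Let $G=\Z_5$ act on $\P^4$ with weights $(0,1,2,3,4)$. The invariant quintic polynomials give a $G$-family over $B=\P^{25}$, with $\lambda=\cO(1)$. The fixed points in $\P^4$ are the co-ordinate points, so for $g\neq 1$ the set $B_g$ is the union of the five hyperplanes where the coefficient of some $x_i^5$ vanishes. This agrees with Lemma \ref{lem.support}.

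At a general point of $B_g$ the quintic has a node at the fixed point, and its quotient is one of the hyperconifolds of \cite{Dav1}. The smooth quotients have $h^{2,1}=21$, so this example lies exactly on the bound in our main theorem.
\end{eg}

Before we look at degenerations in general, let's see what happens when there are no singular fibres. We need to know that universal covers can be taken in families.

\begin{lem}\label{lem.cover}
Let $\cY\to B$ be a smooth projective family of Calabi--Yau quotients with fundamental group $G$, over a normal quasi-projective variety, and suppose it has a section. After a finite \'etale base change we have $\cY=\cX/G$ for a smooth $G$-family $\cX$ on which $G$ acts freely.
\end{lem}
\begin{proof}
Topologically $\cY$ is a fibre bundle with a section, so $\pi_1(\cY)=G\rtimes\pi_1(B)$. After a finite \'etale base change this is a direct product. Let $\cX$ be the finite \'etale cover given by the projection to $G$. Its fibres are the universal covers of the fibres of $\cY$.
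\end{proof}

We also recall that deformations of $X$ are unobstructed, by the Bogomolov--Tian--Todorov theorem. The deformation space of $Y$ is the $G$-fixed locus in that of $X$ so it is smooth too. If $G\neq 1$ then $H^2(Y,\cO)=0$ (for $n=2$ use \eqref{sign}), so any polarization extends over the whole deformation space.

\begin{thm}\label{thm.affine}
Let $M$ be a connected component of the coarse moduli space of polarized Calabi--Yau quotients with $G\neq 1$. Then $M$ is quasi-affine. In particular, a smooth projective family of such manifolds over a complete variety is isotrivial.
\end{thm}
\begin{proof}
By the previous paragraph $M$ is normal. By Viehweg \cite[Theorem 1.13]{Vie} it is quasi-projective, and a positive power of the Hodge line bundle descends to an ample line bundle $L$ on $M$. Moreover there is a finite surjection from a normal variety to $M$ which is induced by a family \cite[Theorem 9.25]{Vie}.

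Pull this family back to its own total space, so that it acquires a section, and apply Lemma \ref{lem.cover}. We get a projective surjection $p:B\to M$ and a $G$-family over $B$ with $B_g=\varnothing$ for $g\neq1$. So $c_1(p^*L)\cap[B]=0$ with rational coefficients, by Lemma \ref{lem.support}. If we intersect with $\dim B-\dim M$ copies of an ample class and push forward we find that $c_1(L)\cap[M]=0$. Since $M$ is normal this means that $L$ is torsion. So $\cO_M$ is ample, which is to say that $M$ is quasi-affine.
\end{proof}

\section{The degeneration}\label{sec.degeneration}

In this section we apply Lemma \ref{lem.cut} to a compactified family of deformations. Fix a Calabi--Yau quotient $Y=X/G$ with $G\neq 1$, and set:
$$h=\dim H^1(Y,T_Y)$$
For threefolds this is $h^{2,1}(Y)$.
\pgap

Since $Y$ is unobstructed and its polarization deforms, it sits in a smooth projective family over a smooth variety $B^o$ of dimension $h$ whose Kodaira--Spencer map is an isomorphism. We are free to shrink $B^o$ and to replace it by finite \'etale covers. So we can assume there is a section, and then Lemma \ref{lem.cover} gives us a $G$-family $\cX^o\to B^o$ of universal covers. We can also assume that the monodromy on $H^n(X,\Z)/\mathrm{torsion}$ is trivial modulo 3. This makes the local monodromies unipotent on any normal crossings compactification of $B^o$.

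Next we compactify. Pull back a general hyperplane section of $\cX^o/G$ to get a $G$-invariant relatively ample divisor $\cH^o\subset\cX^o$. Koll\'ar and Xu \cite{KX} proved that the irreducible components of the moduli space of Calabi--Yau varieties with an ample divisor become projective if we allow semi-log-canonical singularities (see also \cite{Bir}). So after modifying $B^o$ again there is a smooth projective variety $B\supset B^o$, with simple normal crossings boundary, and an extension
$$f:(\cX,\epsilon\cH)\longrightarrow B$$
which for small $\epsilon>0$ is a stable family in the sense of \cite{KolF}. The divisor $K_{\cX/B}$ is $\Q$-Cartier, and every fibre $X_b$ is semi-log-canonical with $K_{X_b}\sim_\Q 0$.

We need three standard facts about such families, all of which can be found in \cite{KolF}.
\begin{enumerate}\setlength{\itemsep}{3pt}
\item[(F1)] The automorphism scheme of a stable family is finite over the base. Since $B$ is normal, the action of $G$ extends to $\cX$.
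\item[(F2)] The fibres are Du Bois \cite{KK}, so the sheaves $R^if_*\cO_\cX$ are locally free. Hence $f$ is a $G$-family.
\item[(F3)] If $B'$ is a smooth variety with a map to $B$ whose image meets $B^o$, then the pull-back $\cX_{B'}$ is klt. If $B'$ is a curve then the pair $(\cX_{B'},X_b)$ is log canonical for all $b\in B'$.
\end{enumerate}
\pgap

By a \emph{Calabi--Yau degeneration} of $Y$ we mean the central fibre $Y_0$ of a flat projective family $\cY$ over a smooth pointed curve, such that the general fibre is deformation equivalent to $Y$, the pair $(\cY,Y_0)$ is log canonical, and $K_\cY\sim_\Q0$. We can now state our main result.

\begin{thm}\label{thm.main}
Take $g_1,\ldots,g_r\in G=\pi_1(Y)$, and let $\overline G$ be the quotient of $G$ by the normal subgroup that they generate.
\begin{enumerate}\setlength{\itemsep}{5pt}
\item If $h\geq r$ then $Y$ has a Calabi--Yau degeneration $Y_0$ such that $\pi_1(Y_0)$ is a quotient of $\overline G$.
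\item If $Y$ is a threefold and $h^{2,1}(Y)\geq 20+r$ then there is a transition \eqref{transition} from $Y$ to a Calabi--Yau threefold $Y'$ such that $\pi_1(Y')$ is a quotient of $\overline G$.
\end{enumerate}
\end{thm}

If the $g_i$ normally generate $G$ then $Y'$ is simply-connected. And by taking $r=1$ we can lower the order of $\pi_1$ whenever it is non-trivial and $h^{2,1}\geq21$, so after finitely many transitions we reach either $\pi_1=1$ or $h^{2,1}\leq 20$. These are the two claims made in the introduction.

The proof takes five lemmas, of which the first two deal with part (1).
\pgap

We'll use the following result from Hodge theory \cite[Corollary 5.23]{CKS}, \cite[\S5]{KolS}. Suppose we have a polarized variation of Hodge structure on the complement of a simple normal crossings divisor in a projective manifold, with unipotent local monodromies. Then:
\begin{itemize}
\item[($*$)] Polynomials in the Chern forms of the Hodge metric on $\Gr_F^p$ are integrable, and as currents they represent the corresponding polynomials in the Chern classes of the canonical extension.
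\end{itemize}
If $\Gr_F^0$ is the last non-zero graded piece, and has rank one, then Griffiths' curvature formula says that the Chern form $\omega$ of its dual is the semi-positive form given by
\begin{equation}\label{curvature}
v\mapsto \|\theta(v)\|^2,\quad\quad \theta(v)\in\Hom(\Gr_F^1,\Gr_F^0)
\end{equation}
up to a positive constant. Here $\theta$ is induced by the Gauss--Manin connection.

\begin{lem}\label{lem.big}
Let $B'\to B$ be a map of smooth projective varieties which is an isomorphism over $B^o$, such that $B'\setminus B^o$ is a simple normal crossings divisor. Then on $B'$ the line bundle $\lambda^{-1}$ is the canonical extension of $\Gr^0_FH^n$. Also $\deg B>0$.
\end{lem}
\begin{proof}
By (F3) the variety $\cX_{B'}$ has rational singularities, so we can compute $R^nf_*\cO$ on a resolution which is an isomorphism over $B^o$. Then the first claim is \cite[Theorem 2.6]{KolH}.

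Over $B^o$ the Kodaira--Spencer map of $\cX$ is injective, because $H^1(Y,T_Y)$ is the invariant part of $H^1(X,T_X)$. The fibres have trivial canonical bundle so $\theta$ is injective too. Hence $\omega$ is positive on $B^o$, and $\deg B=\int\omega^h>0$ by ($*$).
\end{proof}

Through any point $b\in B$ we can choose a smooth curve $T$ which meets $B^o$. The $\Q$-Cartier divisor $K_{\cX_T}$ is trivial on the generic fibre and numerically trivial on $X_b$. So after shrinking $T$ we have $K_{\cX_T}\sim_\Q0$, by Zariski's lemma, and $T\setminus b\subset B^o$.

\begin{lem}\label{lem.pi1}
For any $b\in B$ the group $G$ acts faithfully on $X_b$, and $X_b/G$ is a Calabi--Yau degeneration of $Y$. Its fundamental group is $G/N$, where $N$ is generated by the elements which have a fixed point on $X_b$.
\end{lem}
\begin{proof}
We claim that no $g\neq 1$ fixes a divisor in $\cX_T$ pointwise. Such a divisor would be a component of $X_b$. This fibre is reduced, so $f$ is smooth at a general point of the component, and there $g$ acts trivially on the tangent spaces to both the fibre and the base. Since $g$ has finite order this forces $g=1$.

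So the action on $X_b$ is faithful, and the map from $\cX_T$ to $\cY=\cX_T/G$ is \'etale in codimension one. Taking invariants commutes with base change, so the central fibre of $\cY$ is $X_b/G$. The required properties of $\cY$ now follow from those of $\cX_T$ \cite[Proposition 5.20]{KM}.

Let $\Delta\subset T$ be a small disc around $b$, so that $\cX_\Delta$ retracts onto $X_b$ and has a section. The general fibre is simply-connected, so $\pi_1(\cX_\Delta\setminus X_b)$ is generated by a loop in this section. This group surjects onto $\pi_1(\cX_\Delta)$ because $\cX_\Delta$ is normal, and the loop is contractible in $\cX_\Delta$. Hence $X_b$ is simply-connected. The formula for $\pi_1(X_b/G)$ is then Armstrong's theorem \cite{Arm}.
\end{proof}

By Lemmas \ref{lem.cut} and \ref{lem.big} we have a subvariety
\begin{equation}\label{Z}
Z\subset B_{g_1}\cap\ldots\cap B_{g_r},\quad\quad \dim Z\geq h-r,\quad\quad \deg Z\neq 0
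\end{equation}
and applying Lemma \ref{lem.pi1} at any point of $Z$ proves part (1) of the theorem.
\pgap

From now on $n=3$. For part (2) we need to find a point of $Z$ where the fibre is klt. The idea is that at the other points the Hodge line bundle only sees a variety of dimension at most two, and such a variety has too few moduli to account for $\deg Z$.

Given $b$ and $T$ as above we have a limit mixed Hodge structure $\Hlim$, with rational coefficients. Since $\Gr^0_F\Hlim$ is one-dimensional there is exactly one simple composition factor of $\Hlim$ on which $\Gr_F^0$ is non-zero. Call this pure Hodge structure $P$.

\begin{lem}\label{lem.source}
If $X_b$ is not a normal variety with klt singularities then $\dim\Gr^1_FP\leq 19$.
\end{lem}
\begin{proof}
A ramified base change of $T$ doesn't affect $P$, so we can assume that our family has a semistable model. Running the minimal model program \cite[Theorem 1.1]{Fuj} and shrinking $T$, we get a projective family $\cW\to T$ which agrees with $\cX_T$ away from $b$, has $K_\cW\sim0$, and has a reduced central fibre $S$ such that $(\cW,S)$ is dlt.

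First we show that $S$ is reducible. Pull back $K_\cW+S$ and $K_{\cX_T}+X_b$ to a common resolution. Their difference is supported over $b$ and is $\Q$-linearly trivial over $T$, so it is a multiple of the fibre. Both pairs are log canonical and both have a divisor of discrepancy $-1$ over $b$, so this multiple is zero. Thus the two pairs have the same discrepancies. If $S$ were irreducible there would be only one divisor of discrepancy $-1$. Then $(\cX_T,X_b)$ would be plt, and $X_b$ would be normal and klt by adjunction \cite[\S5.4]{KM}.

Since $S$ is semi-log-canonical the specialization map $H^3(S)\to\Hlim$ is an isomorphism on $\Gr_F^0$ \cite[Theorem 1.2]{KLSV}. So $P$ is a composition factor of $H^3(S)$.

Now recall the structure of a dlt pair \cite[\S4.2]{KolM}. A connected component $V$ of an intersection of $4-q$ components of $S$ is a normal variety of dimension $q$, with rational singularities. It carries an effective divisor $\Delta_V$, containing its intersection with the remaining components of $S$, such that $(V,\Delta_V)$ is dlt and:
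$$K_V+\Delta_V\sim_\Q0$$
By the Mayer--Vietoris spectral sequence $P$ is a composition factor of $H^q(V)$ for one such $V$. Therefore
$$H^q(V,\cO_V)=\Gr_F^0H^q(V)\neq0$$
and by Serre duality $K_V$ is linearly equivalent to an effective divisor. It follows that $\Delta_V=0$ and $K_V\sim0$, and so $V$ has canonical singularities.

We cannot have $q=3$, since $S$ is connected and reducible. So $V$ is a point, an elliptic curve, an abelian surface, or a K3 surface with Du Val singularities. In the first three cases $\dim\Gr^1_FH^q(V)\leq4$. In the last case $P$ is the transcendental part of the cohomology of a projective K3 surface, so its $(1,1)$-part has dimension at most 19.
\end{proof}

\begin{lem}\label{lem.19}
Let $Z\subset B$ be a closed subvariety of dimension $d\geq20$, with $\deg Z\neq0$. Then $X_b$ is normal and klt for some $b\in Z$.
\end{lem}
\begin{proof}
Suppose not, so in particular $Z$ is disjoint from $B^o$. By blowing up $Z$ and resolving we can find $B'\to B$ as in Lemma \ref{lem.big}, with a boundary component $D$ which maps onto $Z$. Let $D^o\subset D$ be the complement of the other boundary components.

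The logarithm of the monodromy around $D$ defines a weight filtration $W$, and each $\Gr^W_w$ is a polarizable variation of Hodge structure on $D^o$ with unipotent local monodromies. Exactly one of them has $\Gr_F^0\neq0$, and we denote it by $\mathbb V$. Canonical extensions are compatible with this construction (see \cite[\S4]{Kaw} or \cite[\S5]{FF}), so by Lemma \ref{lem.big} the line bundle $\lambda^{-1}|_D$ is the canonical extension of $\Gr_F^0\mathbb V$. Let $\omega$ be the resulting Chern form of $\lambda$ on $D^o$.

Take a very general point $b\in D^o$ and a curve $T\subset B'$ transverse to $D$ at $b$. Then $\mathbb V_b$ is a graded piece of $\Hlim$. It is semisimple, so it has $P$ as a direct summand. Because $b$ is very general the projector onto $P$ remains a Hodge class near $b$, so locally $P$ extends to a direct summand of $\mathbb V$. The complementary summand has $\Gr_F^0=0$. Hence at $b$ the map $\theta$ takes values in
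$$\Hom(\Gr_F^1P,\Gr_F^0P)$$
which has dimension at most 19, by Lemma \ref{lem.source} applied to the family over $B'$. So $\omega$ has rank at most 19 at $b$, by \eqref{curvature}. Very general points are dense, so $\omega^{20}=0$ on all of $D^o$, and ($*$) gives:
$$c_1(\lambda|_D)^{20}=0\quad\in H^{40}(D,\C)$$

On the other hand if $A$ is an ample class on $D$ then, by the projection formula, the number $c_1(\lambda|_D)^d\cdot A^{\dim D-d}$ is a positive multiple of $\deg Z$. Since $d\geq 20$ this is a contradiction.
\end{proof}

\begin{lem}\label{lem.transition}
If $X_b$ is normal and klt then $Y_0=X_b/G$ fits into a transition \eqref{transition} from $Y$ to a Calabi--Yau threefold $Y'$, and $\pi_1(Y')\cong\pi_1(Y_0)$.
\end{lem}
\begin{proof}
By (F2) the space $H^3(X_b,\cO)$ is one-dimensional, and by \eqref{sign} the group $G$ acts trivially on it. So the canonical sheaf of $X_b$ has a non-zero invariant section. As $K_{X_b}\sim_\Q0$ this section is a trivialization.

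A non-trivial automorphism of finite order which preserves a volume form cannot fix a divisor pointwise, so $X_b\to Y_0$ is \'etale in codimension one. Hence $Y_0$ is klt and $K_{Y_0}\sim0$, which implies that $Y_0$ has canonical singularities. We also have $H^1(Y_0,\cO)=H^2(Y_0,\cO)=0$, by (F2) again.

Let $\widehat Y\to Y_0$ be a projective crepant model with $\Q$-factorial terminal singularities \cite[\S6.3]{KM}. Both varieties have rational singularities so the same vanishing holds on $\widehat Y$. Gorenstein terminal threefold singularities are isolated hypersurface singularities, and Namikawa and Steenbrink \cite[Theorem 1.3]{NS} proved that a $\Q$-factorial projective threefold with such singularities, with $K\sim0$ and $H^1(\cO)=0$, can be smoothed. The smoothing $Y'$ has trivial canonical bundle, and it is projective because $H^2(\widehat Y,\cO)=0$.

It remains to compare fundamental groups. Resolving klt singularities doesn't change $\pi_1$ \cite{Tak}, so $\pi_1(\widehat Y)\cong\pi_1(Y_0)$. Topologically we get from $\widehat Y$ to $Y'$ by replacing the cone over each link with a Milnor fibre. For an isolated hypersurface singularity of dimension three both the link and the Milnor fibre are simply-connected \cite{Mil}, so $\pi_1(Y')\cong\pi_1(\widehat Y)$ by van Kampen's theorem. This group is finite by Lemma \ref{lem.pi1}.
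\end{proof}

If $h\geq20+r$ then the subvariety \eqref{Z} has dimension at least 20, so by Lemma \ref{lem.19} it contains a point $b$ where $X_b$ is klt. Every $g_i$ has a fixed point on this fibre, and Lemmas \ref{lem.pi1} and \ref{lem.transition} give part (2) of Theorem \ref{thm.main}.

\begin{rem}\label{rem.necessary}
We finish by explaining why the hypothesis $h\geq r$ from part (1) is not enough to produce a limit with canonical singularities.

Let $K=(\Z_2)^2$ act on a product $E=E_1\times E_2\times E_3$ of elliptic curves by changing an even number of signs, and let $X$ be the crepant resolution of $E/K$ given by the $K$-Hilbert scheme. This is a simply-connected Calabi--Yau threefold with
$$H^3(X,\Q)=H^1(E_1,\Q)\otimes H^1(E_2,\Q)\otimes H^1(E_3,\Q)$$
(see \emph{e.g.}~\cite{DW}). Let $g$ translate each factor by a non-zero 2-torsion point. Every element of $K$ acts trivially on some factor, so $g$ acts freely on $E/K$ and hence on $X$. The quotient $Y$ has $\pi_1(Y)=\Z_2$ and $h^{2,1}(Y)=3$, and all its small deformations come from varying the three curves.

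Now take any family of these threefolds over a punctured curve, and make a base change so that each $E_i$ has semistable reduction. If one of them degenerates then $P$ has weight less than three, which is impossible for a limit with canonical singularities \cite{Wan}. If none of them degenerates then there is a smooth limit. In that case any canonical limit is birational to the smooth one, by the comparison of discrepancies in Lemma \ref{lem.source}, so its fundamental group is still $\Z_2$. Thus in this family the fixed points promised by part (1) only appear on fibres which are worse than canonical.
\end{rem}

\end{document}
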